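\documentclass[reqno,11pt]{article}
\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{A short proof of the sticky Kakeya theorem in $\RR^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Kakeya set in $\RR^3$ is sticky if its lines can be chosen from a family of packing dimension two. Wang and Zahl proved that such sets have Hausdorff dimension three. We give a short proof of their theorem, including its stable form for sets that are close to being sticky. The only inputs are the basic inequalities for Shannon entropy and a single application of Bourgain's projection theorem in the plane.
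\end{abstract}

\section{Introduction}

By a \emph{Kakeya set} we mean a compact subset of $\RR^n$ in which every direction is represented by a unit segment. According to the Kakeya conjecture, these sets have full Hausdorff dimension. Davies \cite{Dav} settled the planar case. In $\RR^3$, Wolff \cite{Wol} obtained the lower bound $5/2$. Katz, \L{}aba, and Tao \cite{KLT} went past $5/2$ for upper Minkowski dimension, and in doing so they isolated three features of a small Kakeya set, which they named stickiness, planiness, and graininess.

Wang and Zahl resolved the three-dimensional conjecture in the papers \cite{WZ,WZ2,WZ3}. The first paper treats sticky sets, the second generalizes that result, and the third reduces the conjecture to the generalization. Guth, Wang, and Zahl \cite{GWZ} have since simplified the reduction, keeping the sticky case as an input. The present paper simplifies the first of these three steps.

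We measure the distance between two lines by adding the angle between them to the distance between their points nearest the origin.

\begin{defn}[\cite{WZ}]
Let $\eta\geq0$. A compact set $K\subset\RR^3$ is a Kakeya set \emph{$\eta$-close to being sticky} if some family of lines has the following properties: its packing dimension is at most $2+\eta$, every direction occurs in it, and each of its lines contains a unit segment lying in $K$. When $\eta=0$ we call $K$ a \emph{sticky Kakeya set}.
\end{defn}

We prove the following statement, which combines Theorems 1.1 and $1.1'$ of \cite{WZ}.

\begin{thm}[Wang--Zahl]\label{mainThm}
Given $\eps>0$, there is $\eta>0$ such that $\dim_H K\geq 3-\eps$ whenever $K\subset\RR^3$ is a Kakeya set $\eta$-close to being sticky. In particular, sticky Kakeya sets in $\RR^3$ have Hausdorff (and hence Minkowski) dimension $3$.
\end{thm}

\subsection{A sketch of the proof}

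We write lines as $\{(a+tb,t)\colon t\in\RR\}$ with $a,b\in\RR^2$. Suppose that the smallest possible dimension is $3-\sigma$, with $\sigma>0$.

\medskip
\noindent{\bf Step 1: Self-similarity.}
In Section \ref{discSec} we replace the Kakeya set by a random line with a random point on it, and we measure size by entropy. In Section \ref{extremalSec} we show that a minimizer looks the same at all scales. The lines through a typical point then form a family of dimension $\sigma$.

\medskip
\noindent{\bf Step 2: Grains.}
In Section \ref{grainSec} we choose three independent lines through one point. The chain rule gives both planiness and graininess. After rescaling a tube we obtain a random \emph{frame} $\theta=(t,f)$, consisting of a height and a slope, which is independent of the line. With $n=(1,f)$ and $e=(0,1)$, the frame provides four coordinates on the space of lines:
\begin{equation}\label{coords}
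p=n\cdot(a+tb),\qquad y=e\cdot(a+tb),\qquad g=n\cdot b,\qquad \lambda=e\cdot b.
\end{equation}
The coordinate $p$ labels the grain, and has dimension $1-\sigma$. Given $p$, the pair $G=(y,g)$ has dimension $1$. Given $p$ and $G$, the last coordinate $\lambda$ has dimension $\sigma$.

\medskip
\noindent{\bf Step 3: A sum-product configuration.}
Section \ref{sumProductSec} contains the main new argument. Moving the frame by a small vector $E$ changes $G$ by $\lambda E$. If we move the frame, switch to another line through the point we have reached, and move the frame back, then $G$ becomes $G+\mu E$, where $\mu$ is the difference between the two values of $\lambda$. Here $G$, $E$, and $\mu$ are independent, and $E$ is at least as large as $G$. Nevertheless $G+\mu E$ is no larger than $G$.

This is not yet a contradiction, since $G$ and $E$ could fill out a line. But a second change of frame produces a linear functional under which $G$ has dimension between $\sigma$ and $1-\sigma$. Applying it, we find independent real numbers $U,V,\mu$ for which $U+\mu V$ has at most half the dimension of $(U,V)$. Bourgain's projection theorem \cite{Bou} rules this out.

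\medskip
The reader may find it useful to follow the Heisenberg example of \cite{KLT} through the argument. It lives over $\CC$, and in the coordinates \eqref{coords} it is given by $f=\bar t$, $g=\bar y$, and $p,\lambda\in\RR$.

\subsection{This proof versus the original proof}

The plan of deriving a sum-product contradiction from stickiness, planiness, and graininess is due to Katz and Tao \cite{TaoBlog}; see \cite{Guth} for a survey. Our Steps 1 and 2 are an entropy version of Sections 2--4 of \cite{WZ}. The extremal exponent, self-similarity, and the rescaling that turns local grains into global ones all come from \cite{TaoBlog,WZ}. Unlike \cite{WZ}, we do not use the multilinear Kakeya theorem \cite{BCT}, an $L^2$ argument, or a Lipschitz plane map.

The larger saving comes afterwards. Wang and Zahl prove a new theorem on dot products, using Kaufman's theorem and the radial projection theorem of \cite{OSW}. The latter rests on the Furstenberg set estimate of \cite{OS}, which in turn rests on Bourgain's projection theorem. They then show that the slope is a $C^2$ function of the height, bound its derivative from below, and apply the maximal estimate for cinematic curves from \cite{PYZ}. Step 3 replaces all of this (Sections 5--8 of \cite{WZ}) by a direct appeal to Bourgain's theorem, for which a short proof is now available \cite{ORSW}. One ingredient of Step 3, the upper bound in Lemma \ref{ULem}, is the counterpart of the dot product relation found in \cite[Section 5]{WZ}. We do not treat the generalization in \cite{WZ2}.

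The coordinates \eqref{coords}, their normalized entropies, and the change of frame \eqref{changeFrame} also appear in the recent preprint \cite{OAI} on the Kakeya maximal function. That work takes the three-dimensional Kakeya set theorem as an input. Our bookkeeping is an elementary form of Hrushovski's coarse dimension \cite{Hru}. Conditionally independent copies are a standard device in entropy arguments (see \cite{TaoEnt}), and Lemma \ref{telescope} is in the spirit of the local entropy averages of \cite{HS}.

\section{Discretization}\label{discSec}

\subsection{Variables, refinements and dimension}

Throughout, $\delta$ stands for a sequence $\delta_j\to0$, and for each $j$ we have a finite probability space. A \emph{variable} is a sequence of functions on these spaces. We suppress $j$. We write $\alpha\lessapprox\beta$ if $\alpha\leq\delta^{-o(1)}\beta$, and $\alpha\approx\beta$ if $\alpha\lessapprox\beta\lessapprox\alpha$. Estimates for variables are meant to hold uniformly over all points of positive probability, for large $j$.

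A variable is \emph{discrete} if it takes at most $\delta^{-O(1)}$ values. If $u$ is a bounded variable with values in $\RR^k$ and $s\geq0$, its \emph{discretization}
\[
u_s=\delta^s\lfloor\delta^{-s}u\rfloor
\]
is the corner of the grid cube of side $\delta^s$ that contains $u$. \emph{A subscript on a variable always has this meaning.}

\begin{defn}
A discrete variable $A$ is \emph{uniform of dimension} $h(A)$ if it takes $\lessapprox\delta^{-h(A)}$ values, each with probability $\lessapprox\delta^{h(A)}$. To \emph{refine} is to pass to a subsequence and condition on an event of probability $\approx1$.
\end{defn}

A uniform variable remains uniform, with the same dimension, after any refinement. Thus a refinement never disturbs a dimension that has already been computed.

\begin{lem}\label{uniformLem}
Any countable family of discrete variables can be made uniform by a refinement.
\end{lem}
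\begin{proof}
Say that $A$ has level $\ell$ at a point if its value there has probability in $(2^{-\ell-1},2^{-\ell}]$. Off an event of probability $\delta$, the level is $O_A(\log(1/\delta))$. Let $k\to\infty$ slowly enough with $j$. By pigeonholing, there is an event of probability $\approx1$ on which each of the first $k$ variables has constant level. Conditioned on this event, a variable of level $\ell$ takes at most $2^{\ell+1}$ values, each with probability $\lessapprox2^{-\ell}$. Pass to a subsequence along which $\ell/\log_2(1/\delta)$ converges for every variable in the family.
\end{proof}

Whenever we introduce new variables, we tacitly apply Lemma \ref{uniformLem} to all finite tuples of discretizations, with rational subscripts, of the variables defined so far. This happens only finitely often in any one argument. Tuples with real subscripts are then uniform too, because each value of $u_s$ occurs together with $O(\delta^{-k|s-r|})$ values of $u_r$. So all the discrete variables below are uniform.

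The Shannon entropy of a uniform variable $A$ is $(h(A)+o(1))\log(1/\delta)$. Hence $h(A|B)=h(A,B)-h(B)$ satisfies the chain rule and the inequalities $0\leq h(A|B,C)\leq h(A|B)$. We say that $B$ \emph{determines} $A$, and write $A\prec B$, if $h(A|B)=0$. We write $A\perp B\mid Z$ if $h(A|B,Z)=h(A|Z)$, and $A\perp B$ if $h(A|B)=h(A)$. These last two relations are symmetric in $A$ and $B$. We will use the following rules constantly.

\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} If each value of $B$ occurs together with $\lessapprox\delta^{-c}$ values of $A$, then $h(A|B)\leq c$. In particular $h(u_0)=0$, and $h(u_s|u_r)\leq k(s-r)$ for $r\leq s$. If the value of $B$ locates $u$ up to an error $\lessapprox\delta^s$, then $u_s\prec B$.

\item\label{H2} Suppose that $A\perp B\mid Z$ and $C\prec(A,Z)$. Then $C\perp B\mid Z$ and $A\perp B\mid(Z,C)$. This follows from the chain rule.

\item\label{H3} After a refinement, a bounded variable $u$ satisfies either $|u|\approx1$, or $|u|\leq\delta^c$ for a constant $c>0$. (Along a subsequence a median of $|u|$ satisfies one of these; condition on $|u|$ being at least, or at most, that median.) The second alternative is impossible if $h(u_s)>0$ for all small $s>0$.
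\end{enumerate}

We need two operations on the probability space.

\begin{lem}[Freezing]\label{freezeLem}
A discrete variable $Z$ has a value $z$ such that, after conditioning on $Z=z$, every discrete variable $A$ defined so far is uniform of dimension $h(A|Z)$.
\end{lem}
\begin{proof}
Call $z$ bad for $(A,\eps)$ if its probability is less than $\delta^{h(Z)+\eps}$, or if it occurs together with more than $\delta^{-h(A|Z)-\eps}$ values of $A$. As $Z$ and $(A,Z)$ are uniform, the bad values have total probability $\lessapprox\delta^\eps$. Given a value that is not bad, each value of $A$ has probability $\lessapprox\delta^{h(A|Z)-\eps}$. It is enough to treat countably many $A$. Choose $z$ that is not bad for the first $k$ of them with $\eps=1/k$, where $k\to\infty$ slowly.
\end{proof}

\begin{lem}[Copying over $Z$]\label{copyLem}
Let $Z$ be discrete. After extending and refining the probability space, every variable $A$ defined so far has copies $A'$ and $A''$ with the following properties. We have $Z'=Z''=Z$. The primed variables have the same joint dimensions and obey the same pointwise relations as the original ones, and so do the doubly primed variables. Finally, for discrete $A,B,C$,
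\begin{equation}\label{copyEq}
h(A,B',C''|Z)=h(A|Z)+h(B|Z)+h(C|Z).
\end{equation}
\end{lem}
\begin{proof}
Discard the values of $Z$ whose probability is less than half the average. The remaining values have probability $\approx\delta^{h(Z)}$. Now sample $Z$, and then sample three points of the space independently given $Z$. A value of $(A,B',C'',Z)$ has probability
\[
\frac{\PP(A=\alpha,Z=z)\,\PP(B=\beta,Z=z)\,\PP(C=\gamma,Z=z)}{\PP(Z=z)^2}
\lessapprox\delta^{h(Z)+h(A|Z)+h(B|Z)+h(C|Z)}.
\]
This bound survives Lemma \ref{uniformLem}, and gives the inequality $\geq$ in \eqref{copyEq}. The reverse inequality is subadditivity.
\end{proof}

\subsection{The exponent $\sigma$}

\begin{defn}
A \emph{configuration} consists of variables $L=(a,b)\in[-1,1]^2\times[-1,1]^2$ and $t\in[-1,1]$ such that
\begin{equation}\label{configEq}
h(L_s)=h(b_s)=2s\quad(0\leq s\leq1),\qquad h(t_1|L_1)=1.
\end{equation}
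We put $x=a+tb$ and $X=(x,t)$.
\end{defn}

Thus $L$ is a random line from a sticky family, and $X$ is a random point on it. By \ref{H1} and the chain rule, the last condition in \eqref{configEq} implies
\begin{equation}\label{tFull}
L_1\perp t_1,\qquad h(t_s|t_r,L_1)=s-r\quad(0\leq r\leq s\leq1).
\end{equation}

Define $\sigma\geq0$ by $3-\sigma=\inf h(X_1)$, where the infimum is over all configurations and all sequences $\delta$. A configuration attaining the infimum is \emph{extremal}. Extremal configurations exist by a diagonal argument. Indeed, take a minimizing sequence of configurations. From the $j$-th, select one term with $\delta<1/j$ for which the uniformity bounds hold with error at most $1/j$ in the exponent, for $X_1$, for $(L_1,t_1)$, and for $L_s$ and $b_s$ with $s$ among the first $j$ rationals in $[0,1]$. The selected terms form an extremal configuration.

\subsection{From $\sigma$ to Hausdorff dimension}

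The next proposition reduces Theorem \ref{mainThm} to the assertion that $\sigma=0$.

\begin{prop}\label{reductionProp}
Given $\eps>0$, there is $\eta>0$ such that $\dim_HK\geq3-\sigma-\eps$ whenever $K\subset\RR^3$ is a Kakeya set $\eta$-close to being sticky.
\end{prop}
\begin{proof}
Put $\gamma=3-\sigma-\eps$. If the claim fails, then for each $j$ there is a set $K$ that is $(1/j)$-close to being sticky and has $\dim_HK<\gamma$. We use it to build the $j$-th term of a configuration.

Dilate $K$ so that it lies in $B(0,1/2)$. For each $b\in[0,1]^2$, choose a line $\{(a(b)+tb,t)\}$ from the dilated family. This line lies in $K$ for an interval of $t$ of length $w>0$, with $w$ independent of $b$. In particular $a(b)\in[-1,1]^2$. On this range $(a,b)$ are bi-Lipschitz coordinates for lines, so the set of pairs $(a(b),b)$ has packing dimension at most $2+1/j$. It is therefore a countable union of sets of upper box dimension less than $2+2/j$. Hence there are a set $B\subset[0,1]^2$ of positive outer measure and a constant $C$ such that $\{(a(b),b)\colon b\in B\}$ meets at most $C\rho^{-2-2/j}$ grid cubes of side $\rho$, for every $\rho\leq1$.

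Let $k_0$ be large in terms of $j,w,B,C$. We can cover $K$ by sets $S_k\subset[-1,1]^3$, $k\geq k_0$, where $S_k$ is a union of at most $2^{k\gamma}$ dyadic cubes of side $2^{-k}$. Let $B_k$ consist of those $b\in B$ for which
\[
I(b,k)=\{t\colon(a(b)+tb,t)\in S_k\}
\]
has measure at least $k^{-2}$. The sum $\sum_{k\geq k_0}k^{-2}$ is smaller than both $w$ and the outer measure of $B$. So the sets $B_k$ cover $B$, and one of them has outer measure at least $k^{-2}$. Fix this $k$ and let $\delta=2^{-k}$. Since $k_0$ is large, we have $\delta<1/j$ and $C,k^4\leq\delta^{-1/j}$.

Choose one $b\in B_k$ in each grid square of side $\delta$ that meets $B_k$. For each such $b$, choose one $t\in I(b,k)$ in each grid interval of length $\delta$ that meets $I(b,k)$. This gives at least $k^{-4}\delta^{-3}$ triples $(a(b),b,t)$, and we give them equal probability.

Now let $j\to\infty$ and refine. We obtain $h(b_1,t_1)=3$, $h(L_s)\leq2s$, and $h(X_1)\leq\gamma$. It follows that $h(t_1|L_1)\geq1$ and $h(b_s)\geq h(b_1)-2(1-s)=2s$, so \eqref{configEq} holds. As $\gamma<3-\sigma$, this contradicts the definition of $\sigma$.
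\end{proof}

\section{Extremal configurations are self-similar}\label{extremalSec}

The goal of this section is the following.

\begin{prop}\label{selfSimilar}
In an extremal configuration, for $0\leq s\leq1$,
\[
h(X_s)=(3-\sigma)s,\qquad h(L_s|X_s)=h(L_s|X_1)=\sigma s.
\]
\end{prop}

Both of the lemmas in its proof will be used again in Section \ref{grainSec}. Given a configuration and $0\leq r<s\leq1$, write
\begin{equation}\label{rescale}
\tilde L=(\tilde a,\tilde b)=\delta^{-r}(L-L_r),\qquad
\tilde x=\tilde a+t\tilde b=\delta^{-r}(x-a_r-tb_r).
\end{equation}
For $0\leq c\leq s-r$ we have $h(\tilde L_c|L_r)=h(\tilde b_c|L_r)=2c$ by \eqref{configEq}, and $h(t_c|L_1)=c$ by \eqref{tFull}. So if we freeze $L_r$ and replace $\delta$ by $\delta^{s-r}$, which divides all subscripts and dimensions by $s-r$, then $(\tilde L,t)$ becomes a configuration. We call it the \emph{rescaling} to $[r,s]$.

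\begin{lem}\label{lowerLem}
In any configuration, $h(x_s|L_r,t_1)\geq(2-\sigma)(s-r)$ for $0\leq r\leq s\leq1$.
\end{lem}
\begin{proof}
We may assume that $r<s$. Then
\[
h(x_s|L_r,t_1)=h(\tilde x_{s-r}|L_r,t_1)=h(\tilde x_{s-r}|L_r,t_{s-r})\geq(2-\sigma)(s-r).
\]
The first step is \eqref{rescale}. The second is \ref{H2}, since $L_1\perp t_1$ and $\tilde x_{s-r}\prec(L_1,t_{s-r})$. The third is the definition of $\sigma$, applied to the rescaling.
\end{proof}

The next lemma says that if a bound of this kind is sharp on $[0,1]$, then it is sharp at every scale.

\begin{lem}\label{telescope}
In a configuration, let $Z\perp L_1$, and let $u$ be a bounded variable with $u_s\prec(L_s,Z)$ for $0\leq s\leq1$. Suppose that $h(u_1|Z)\leq\gamma$, and that $h(u_s|L_r,Z)\geq\gamma(s-r)$ for $0\leq r\leq s\leq1$. Then for $0\leq s\leq1$,
\[
h(u_s|Z)=\gamma s,\qquad h(L_s|u_s,Z)=h(L_s|u_1,Z)=(2-\gamma)s.
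\]
\end{lem}
\begin{proof}
We have
\[
\gamma\geq h(u_s|Z)+h(u_1|u_s,Z)\geq h(u_s|Z)+h(u_1|L_s,Z)\geq\gamma s+\gamma(1-s).
\]
Equality must hold throughout, so $h(u_s|Z)=\gamma s$ and $L_s\perp u_1\mid(u_s,Z)$. Finally, $h(L_s|u_s,Z)=h(L_s|Z)-h(u_s|Z)=(2-\gamma)s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{selfSimilar}]
By Lemma \ref{lowerLem} and extremality, Lemma \ref{telescope} applies with $u=x$, $Z=t_1$, and $\gamma=2-\sigma$. It gives $h(L_s|X_1)=\sigma s$ and $h(x_s|t_1)=(2-\sigma)s$. By \ref{H2} we have $h(x_s|t_s)=h(x_s|t_1)$, so $h(X_s)=(3-\sigma)s$. Hence $h(L_s|X_s)=h(L_s,t_s)-h(X_s)=\sigma s$.
\end{proof}

\section{Planiness and graininess from the chain rule}\label{grainSec}

From now on we assume that $\sigma>0$. Given a line $L$ and a frame $\theta=(t,f)$, define $p,y,g,\lambda$ by \eqref{coords}, and put
\[
G=(y,g),\qquad q=(p,y,g).
\]
For bounded $\theta$, the linear maps $x\mapsto(p,y)$, $b\mapsto(g,\lambda)$, and $L\mapsto(q,\lambda)$ are uniformly bi-Lipschitz. The main result of this section is as follows.

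\begin{prop}\label{grainProp}
There are a configuration $(L,t)$ and a variable $f\in[-1,1]$ such that, with $\theta=(t,f)$, the following hold for $0\leq s\leq1$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item\label{Pa} {\bf The frame is independent of the line.} $L_1\perp\theta_1$, and $h(t_1|\theta_s)=1-s$.
\item\label{Pb} {\bf Graininess.} $h(p_s|\theta_1)=(1-\sigma)s$, and $L_s\perp p_1\mid(p_s,\theta_1)$.
\item\label{Pc} {\bf Planiness.} $h(q_s|\theta_1)=(2-\sigma)s$, and $h(\lambda_s|q_s,\theta_1)=h(\lambda_s|q_1,\theta_1)=\sigma s$.
\end{enumerate}
\end{prop}

\subsection{Three lines through a point}

Take an extremal configuration and copy it over $X_1$. This gives lines $L,L',L''$ that pass within $O(\delta)$ of $X$. Put
\[
W(s)=(X_s,L_s,L'_s,L''_s).
\]
By \eqref{copyEq} and Proposition \ref{selfSimilar},
\[
h(L'_s,L''_s|L_1,X_1)=2\sigma s\geq h(L'_s,L''_s|X_s).
\]
Thus $(L'_s,L''_s)\perp(L_1,X_1)\mid X_s$. Using \ref{H2} and then \eqref{tFull}, we obtain
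\begin{gather}
W(s)\perp(L_1,t_1)\mid(L_s,t_s),\label{Windep}\\
h(t_r|W(s),L_1)=r-s\qquad(s\leq r\leq1).\label{tFree}
\end{gather}
The same statements hold with $L'$ or $L''$ in place of $L$.

Given $X_1$, the direction $b'_s$ determines $L'_s$. Hence $h((b'-b'')_s)\geq h(L'_s|X_1,L''_1)=\sigma s$, and by \ref{H3} we may assume that $|b'-b''|\approx1$. After refining, and exchanging the two coordinates of $\RR^2$ if necessary, we have
\[
n\cdot(b'-b'')=0,\qquad n=(1,f),\qquad |f|\leq1,
\]
for a variable $f$. Note that $|e\cdot(b'-b'')|\approx1$, and therefore $f_s\prec(L'_s,L''_s)$. Let $v=(b,1)$, $v'=(b',1)$, and $v''=(b'',1)$. The vector
\[
N=(n,-n\cdot b')\in\RR^3
\]
is orthogonal to $v'$ and $v''$. The next lemma says that near $X$, the Kakeya set consists of few slabs with normal $N$.

\begin{lem}\label{localGrain}
Let $0<r\leq1/2$, $W=W(r)$, and $Y=\delta^{-r}(X-X_r)$. Then
\begin{equation}\label{localGrainEq}
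h((N\cdot Y)_r|W)\leq(1-\sigma)r.
\end{equation}
Furthermore, after a refinement $|n\cdot(b-b')|\leq\delta^c$ for some $c>0$.
\end{lem}
\begin{proof}
Let $z=\delta^{-r}(t-t_r)$ be the last coordinate of $Y$. Then
\[
Y=\delta^{-r}(a+t_rb-x_r,\,0)+zv.
\]
The value of $(W,L_1)$ locates both $v$ and the first term up to an error $O(\delta^{1-r})=O(\delta^r)$. On the other hand, $h(z_r|W,L_1)=r$ by \eqref{tFree}. So for any bounded variable $m\in\RR^3$ with $m_r\prec W$,
\begin{equation}\label{slide}
h((m\cdot Y)_r|W,L_1)=
\begin{cases}0&\text{if }m\cdot v=0,\\ r&\text{if }|m\cdot v|\approx1.\end{cases}
\end{equation}
The same holds for $(L',v')$ and $(L'',v'')$, since the formula for $Y$ then acquires only an error $O(\delta^{1-r})$.

Take $m=(e,-e\cdot b'')$, so that $m\cdot v''=0$ and $|m\cdot v'|\approx1$. Put $A=(N\cdot Y)_r$ and $B=(m\cdot Y)_r$. By \eqref{slide}, $A\prec(W,L'_1)$ and $(A,B)\prec(W,L''_1)$. Hence
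\begin{align*}
(3-\sigma)r=h(X_{2r}|X_r)\geq h(Y_r|W)
&\geq h(A|W)+h(B|A,W)+h(z_r|A,B,W)\\
&\geq h(A|W)+h(B|W,L'_1)+h(z_r|W,L''_1)\\
&=h(A|W)+2r.
\end{align*}
This is \eqref{localGrainEq}. If $|N\cdot v|\approx1$, then \eqref{slide} would give $h(A|W)\geq r$, which is impossible as $\sigma>0$. Since $N\cdot v=n\cdot(b-b')$, the last assertion follows from \ref{H3}.
\end{proof}

\subsection{Proof of Proposition \ref{grainProp}}

By Lemma \ref{localGrain}, we can fix $0<r\leq1/2$ with
\begin{equation}\label{plany}
|n\cdot(b-b')|\leq\delta^{2r}.
\end{equation}
Let $W,Y,z$ be as above for this $r$. We will show that the rescaling to $[r,2r]$ has the required properties. Define $\tilde L$ and $\tilde x$ by \eqref{rescale}, put $\theta=(t,f)$, and let $q=(p,y,g)$ be the coordinates of $\tilde L$ in the frame $\theta$.

\medskip
\noindent{\bf Step 1: The frame.}
We have $\theta_s\prec W(s)$. So \eqref{Windep}, \eqref{tFull}, and \eqref{tFree} give
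\begin{equation}\label{step1}
\begin{gathered}
h(L_1|L_r,\theta_r)\geq h(L_1|W)=h(L_1|L_r,t_r)=h(L_1|L_r),\\
h(t_r|L_r,\theta_s)\geq h(t_r|W(s),L_1)=r-s\qquad(s\leq r).
\end{gathered}
\end{equation}

\noindent{\bf Step 2: An upper bound for $p$.}
Expanding the definitions,
\[
p-N\cdot Y=n\cdot\delta^{-r}(x_r-a_r-t_rb_r)+z\,n\cdot(b'-b_r).
\]
The last term is $O(\delta^r)$ by \eqref{plany}. The vector $\delta^{-r}(x_r-a_r-t_rb_r)$ is bounded and is a function of $W$, and $n_r\prec W$. Thus $p_r\prec((N\cdot Y)_r,W)$. Also $p_r\prec(L_1,\theta_r)$, while $W\perp L_1\mid(L_r,\theta_r)$ by \eqref{Windep} and \ref{H2}. Therefore
\begin{equation}\label{step2}
h(p_r|L_r,\theta_r)=h(p_r|W)\leq(1-\sigma)r.
\end{equation}

\noindent{\bf Step 3: An upper bound for $q$.}
By \eqref{plany}, $g=\delta^{-r}n\cdot(b'-b_r)+O(\delta^r)$. Together with \eqref{rescale} and $r\leq1/2$, this shows that $(q_r,\theta_r)\prec(L_r,X_1,L'_1,L''_1)$. By \eqref{copyEq} and Proposition \ref{selfSimilar}, it follows that
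\[
h(L_{2r}|q_r,L_r,\theta_r)\geq h(L_{2r}|L_r,X_1)=\sigma r.
\]
Since $q_r\prec(L_{2r},\theta_r)$, we conclude that
\begin{equation}\label{step3}
h(q_r|L_r,\theta_r)=h(L_{2r}|L_r,\theta_r)-h(L_{2r}|q_r,L_r,\theta_r)\leq(2-\sigma)r.
\end{equation}

\noindent{\bf Step 4: Equality at all scales.}
Pass to the rescaling to $[r,2r]$ and drop the tildes. Then \eqref{step1} gives \ref{Pa}, while \eqref{step2} and \eqref{step3} become
\[
h(p_1|\theta_1)\leq1-\sigma,\qquad h(q_1|\theta_1)\leq2-\sigma.
\]
For $0\leq c\leq s\leq1$, the independence in \ref{Pa} and Lemma \ref{lowerLem} give
\[
h(p_s,y_s|L_c,\theta_1)=h(x_s|L_c,\theta_1)=h(x_s|L_c,t_1)\geq(2-\sigma)(s-c).
\]
Also $h(y_s|L_c,\theta_1)\leq s-c$. So Lemma \ref{telescope}, with $Z=\theta_1$, applies to $p$ with $\gamma=1-\sigma$ and to $q$ with $\gamma=2-\sigma$. This proves \ref{Pb} and \ref{Pc}, since $L_s$ and $\lambda_s$ determine each other given $(q_s,\theta_1)$. \qed

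\section{The grains contain a sum-product configuration}\label{sumProductSec}

In this section we show that Proposition \ref{grainProp} is incompatible with the following form of Bourgain's projection theorem. The translation from the usual form is given in Section \ref{BourgainSec}.

\begin{prop}\label{BourgainProp}
Let $U,V,\mu$ be bounded real-valued variables and let $c,\kappa>0$. Suppose that $\mu_c\perp(U_c,V_c)$, that $h(U_c,V_c)<2c$, and that
\[
h(U_s,V_s)\geq\kappa s,\qquad h(\mu_s)\geq\kappa s\qquad(0\leq s\leq c).
\]
Then $h((U+\mu V)_c)>\frac12h(U_c,V_c)$.
\end{prop}

\subsection{Three frames for one line}

Let $(L,\theta)$ be as in Proposition \ref{grainProp}. We replace $L$ and $\theta$ by $L_1$ and $\theta_1$, so that both are discrete. This moves the coordinates \eqref{coords} by $O(\delta)$ and does not affect \ref{Pa}--\ref{Pc}. For the rest of the section,
\[
r=1/3\qquad\text{and}\qquad 0\leq s\leq r.
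\]
Copy over $(L,\theta_r)$. This gives two further frames
\[
\theta'=\theta+\delta^rF,\qquad\theta''=\theta+\delta^rE,
\]
where $F=(\tau,\varphi)$ and $E$ are bounded. The copies $q'=(p',G')$ and $q''=(p'',G'')$ are the coordinates of the same line $L$ in these frames. The coordinate $\lambda$ does not depend on the frame. Write $\langle(\tau,\varphi),(y,g)\rangle=\tau g+\varphi y$. From \eqref{coords} we get
\begin{equation}\label{changeFrame}
G'=G+\delta^r\lambda F,\qquad p'=p+\delta^r\langle F,G\rangle+\delta^{2r}\tau\varphi\lambda,
\end{equation}
and similarly for $q''$, with $E$ in place of $F$.

Let $\Theta=(\theta,\theta',\theta'')$. By \eqref{copyEq} and \ref{Pa}, $h(\Theta|L)=h(\theta_r)+3h(\theta|\theta_r)\geq h(\Theta)$. That is,
\begin{equation}\label{ThetaIndep}
L\perp\Theta.
\end{equation}
By \ref{H2}, if a conditional dimension involves only $L$ and one frame, and that frame is among the conditions, then we may add the other frames to the conditions without changing it. We will do so freely. Next, \eqref{copyEq} and \ref{Pa} give
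\begin{equation}\label{ELarge}
h(E_s|L,\theta,\theta')\geq h(t''_{r+s}|L,\theta,\theta')=h(t_{r+s}|\theta_r)=s.
\end{equation}
In the same way $h(\tau_s)\geq s$, so we may assume that $|\tau|\approx1$.

We now localize, by setting
\[
Z=(\theta,\theta',p_{2r},G_r),\qquad\Gamma=\delta^{-r}(G-G_r),\qquad
U=\langle F,\Gamma\rangle,\qquad V=\langle F,E\rangle.
\]

\begin{lem}\label{ZLem}
Each of $(\Theta,q_1)$, $(\Theta,q'_1)$, and $(\Theta,q''_1)$ determines $Z$. Furthermore,
\begin{gather}
h(\lambda_s|Z)=h(\lambda_s|\Theta,q_1)=h(\lambda_s|\Theta,q'_1)=h(\lambda_s|\Theta,q''_1)=\sigma s,\label{lambdaDim}\\
h(\Gamma_s|Z)=s.\label{GammaDim}
\end{gather}
\end{lem}
\begin{proof}
By \eqref{changeFrame}, $G=G'+O(\delta^r)$ and $p=p'-\delta^r\langle F,G'\rangle+O(\delta^{2r})$. These formulas and their analogues for $q''$ prove the first claim. The last three dimensions in \eqref{lambdaDim} equal $\sigma s$ by \ref{Pc} and \eqref{ThetaIndep}. So does the first, by \ref{Pc}, because $(\theta,q_s)\prec Z\prec(\Theta,q_1)$.

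For $0\leq c\leq2r$, parts \ref{Pb} and \ref{Pc} give
\[
h(G_c|p_{2r},\theta)=h(G_c|p_c,\theta)=(2-\sigma)c-(1-\sigma)c=c.
\]
Subtracting the case $c=r$ from the case $c=r+s$ gives \eqref{GammaDim}.
\end{proof}

\subsection{A projection of intermediate dimension}

The next lemma says that $U$ is neither concentrated nor of full dimension. It cannot be too large, because it can be read from the fine digits of $p'$. It cannot be too small, because it records either $\lambda$ or $g$.

\begin{lem}\label{ULem}
There is $0<c\leq r$ such that $\sigma s\leq h(U_s|Z)\leq(1-\sigma)s$ for $0\leq s\leq c$.
\end{lem}
\begin{proof}
We begin with the upper bound. By \eqref{lambdaDim}, $\lambda_r\perp(\Theta,q_1)\mid Z$, and $U_s\prec(\Theta,q_1)$. By \ref{Pb}, $L_{2r}\perp p_1\mid(p_{2r},\theta,\theta')$, and $(U_s,Z,\lambda_r)\prec(L_{2r},\theta,\theta')$. Applying \ref{H2} to these two facts in turn,
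\[
h(U_s|Z)=h(U_s|Z,\lambda_r)=h(U_s|Z,\lambda_r,p_1).
\]
By \eqref{changeFrame},
\[
p'-\delta^{2r}U=p+\delta^r\langle F,G_r\rangle+\delta^{2r}\tau\varphi\lambda.
\]
Since $3r=1$, the value of $(Z,\lambda_r,p_1)$ locates the right side up to an error $O(\delta)$. So this triple determines $p'_{2r}$, and together with $p'_{2r+s}$ it determines $U_s$. By \ref{Pb} for the frame $\theta'$,
\[
h(U_s|Z)\leq h(p'_{2r+s}|p'_{2r},\theta')=(1-\sigma)s.
\]
For the lower bound we apply \ref{H3} to $\varphi$.

\medskip
\noindent{\bf Case 1: $|\varphi|\approx1$.}
Take $c=r$. Since $\langle F,F\rangle=2\tau\varphi$, \eqref{changeFrame} gives
\[
U=\delta^{-r}\langle F,G'-G_r\rangle-2\tau\varphi\lambda.
\]
The value of $(Z,\Theta,q'_1)$ locates the first term up to an error $O(\delta^{2r})$, and $|\tau\varphi|\approx1$. By Lemma \ref{ZLem},
\[
h(U_s|Z)\geq h(U_s|\Theta,q'_1)=h(\lambda_s|\Theta,q'_1)=\sigma s.
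\]

\noindent{\bf Case 2: $|\varphi|\leq\delta^c$ for some $0<c\leq r$.}
Now $U=\tau\delta^{-r}(g-g_r)+O(\delta^c)$, so $g_{r+s}\prec(U_s,Z)$ for $s\leq c$. Since $(g,\lambda)$ are coordinates for the direction $b$, \eqref{configEq} and \ref{Pa} give
\[
h(g_{r+s}|L_r,\theta)\geq h(b_{r+s}|L_r,\theta)-h(\lambda_{r+s}|\lambda_r)\geq2s-s=s.
\]
Using both parts of \ref{Pb}, we conclude that
\begin{align*}
h(U_s|Z)\geq h(g_{r+s}|L_r,p_{2r},\theta)&=h(g_{r+s}|L_r,p_{r+s},\theta)\\
&\geq h(g_{r+s}|L_r,\theta)-h(p_{r+s}|p_r,\theta)\geq\sigma s.\qedhere
\end{align*}
\end{proof}

\begin{rem}
Lemma \ref{ULem} already gives $\sigma\leq1/2$, which is Wolff's exponent. In the Heisenberg example $U$ is real up to an additive constant, so the complex analogues of both bounds are attained.
\end{rem}

\subsection{Proof of Theorem \ref{mainThm}}

By Proposition \ref{reductionProp}, it remains to derive a contradiction from the assumption that $\sigma>0$.

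\medskip
\noindent{\bf Step 1: A second line.}
Copy over $(\Theta,q''_1,Z)$. We need only one copy, which we mark with a star. Geometrically, $L^*$ is a second line that meets $L$ at height $t''$. The variables $Z,F,E$ are equal to their copies, and hence
\begin{equation}\label{sameDim}
h(\Gamma^*_s|Z)=h(\Gamma_s|Z)=s,\qquad h(U^*_s|Z)=h(U_s|Z).
\end{equation}
Since $q''_1$ also equals its copy, \eqref{changeFrame} gives $G^*+\delta^r\lambda^*E=G+\delta^r\lambda E+O(\delta)$. Putting $\mu=\lambda-\lambda^*$, we arrive at the key identities
\begin{equation}\label{key}
\Gamma^*=\Gamma+\mu E+O(\delta^{2r}),\qquad U^*=U+\mu V+O(\delta^{2r}).
\end{equation}

\noindent{\bf Step 2: $\Gamma$, $E$, and $\mu$ are independent.}
The variables $Z$ and $\Gamma$ are functions of $(L,\theta,\theta')$, and $E$ is a function of $(\theta,\theta'')$. So \eqref{ThetaIndep}, \ref{H2}, and \eqref{ELarge} give
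\begin{equation}\label{GammaE}
\Gamma_s\perp E_s\mid Z,\qquad h(E_s|Z)\geq s.
\end{equation}
By \eqref{copyEq} and Lemma \ref{ZLem}, $h(\lambda^*_s|L,\Theta)=h(\lambda_s|\Theta,q''_1)=\sigma s$. Combining this with \eqref{lambdaDim},
\[
h(\lambda_s,\lambda^*_s|Z,\Gamma_s,E_s)\geq h(\lambda_s|\Theta,q_1)+h(\lambda^*_s|L,\Theta)=2\sigma s\geq h(\lambda_s,\lambda^*_s|Z).
\]
Therefore
\begin{equation}\label{muIndep}
\mu_s\perp(\Gamma_s,E_s)\mid Z,\qquad h(\mu_s|Z)\geq h(\lambda^*_s|L,\Theta)=\sigma s.
\end{equation}
Now freeze $Z$. Then Lemma \ref{ULem}, \eqref{sameDim}, \eqref{GammaE}, and \eqref{muIndep} hold without the conditioning on $Z$. The vector $F$ is no longer random, so $U,U^*,V$ are the images of $\Gamma,\Gamma^*,E$ under one fixed linear functional of bounded norm. In particular $U_s\perp V_s$ and $\mu_s\perp(U_s,V_s)$. By \ref{H3}, we may assume that $|\mu|\approx1$.

\medskip
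\noindent{\bf Step 3: $V$ is at least as large as $U$.}
By \eqref{key}, the pairs $(\Gamma_s,\Gamma^*_s)$ and $(\Gamma_s,E_s)$ determine each other given $\mu_s$. Hence
\[
h(\Gamma_s|\Gamma^*_s,\mu_s)=h(\Gamma_s,E_s|\mu_s)-h(\Gamma^*_s|\mu_s)\geq2s-s=h(\Gamma_s).
\]
So $\Gamma_s\perp(\Gamma^*_s,\mu_s)$, and thus $U_s\perp(U^*_s,\mu_s)$. Using \eqref{key} again,
\[
h(U_s)=h(U_s|U^*_s,\mu_s)\leq h(V_s).
\]

\noindent{\bf Step 4: The contradiction.}
Let $c$ be as in Lemma \ref{ULem}. That lemma gives $h(U_s,V_s)\geq\sigma s$ for $s\leq c$, and $h(U_c,V_c)\leq(2-\sigma)c<2c$. In view of Step 2, all the hypotheses of Proposition \ref{BourgainProp} hold with $\kappa=\sigma$. But by \eqref{key}, \eqref{sameDim}, and Step 3,
\[
h((U+\mu V)_c)=h(U^*_c)=h(U_c)\leq\tfrac12\big(h(U_c)+h(V_c)\big)=\tfrac12h(U_c,V_c).
\]
This contradicts Proposition \ref{BourgainProp}. Hence $\sigma=0$. \qed

\section{Proof of Proposition \ref{BourgainProp}}\label{BourgainSec}

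We use Bourgain's projection theorem \cite{Bou} in the form that applies to all dense subsets at once; see He \cite{He}. The statement below is \cite[Theorem 1.3]{ORSW}, with the two non-concentration exponents taken equal. We write $\mathcal{E}_\delta$ for the $\delta$-covering number and $|\cdot|$ for Lebesgue measure. In this statement $\delta$ is a single number.

\begin{thm}[Bourgain]\label{BourgainThm}
Given $0<\alpha<2$ and $\kappa>0$, there are $\eps,\eta>0$ such that the following holds for all sufficiently small $\delta$. Let $S\subset B(0,\delta^{-\eps})\subset\RR^2$ be a finite union of discs of radius $\delta$ with $|S|\leq\delta^{2-\alpha}$, and let $\nu$ be a probability measure on the unit circle. Suppose that for all balls $B$ of radius $\rho$,
\[
|S\cap B|\leq\delta^{-\eps}\rho^\kappa|S|\quad(\rho\geq\delta),\qquad
\nu(B)\leq\delta^{-\eps}\rho^\kappa\quad(\rho>0).
\]
Then for all unit vectors $\omega$ outside a set of $\nu$-measure less than $\delta^\eps$,
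\[
\mathcal{E}_\delta(\omega\cdot S')>\delta^{-\eta}\mathcal{E}_\delta(S)^{1/2}
\qquad\text{whenever }S'\subset S\text{ and }|S'|>\delta^\eps|S|.
\]
\end{thm}

\begin{proof}[Proof of Proposition \ref{BourgainProp}]
Replacing $\delta$ by $\delta^c$, we may assume that $c=1$. Note that $\kappa\leq h(\mu_1)\leq1$. Put $P=(U,V)$, fix $\alpha$ with $h(P_1)<\alpha<2$, and let $\eps,\eta$ be given by Theorem \ref{BourgainThm}.

Let $\mathcal{A}$ be the set of values of $P_1$ whose probability is at least a quarter of the average, and define $\mathcal{M}$ in the same way for $\mu_1$. Each set carries probability at least $3/4$. By uniformity, $\#\mathcal{A}\approx\delta^{-h(P_1)}$ and every point of $\mathcal{A}$ has probability $\approx1/\#\mathcal{A}$. The same is true for $\mathcal{M}$ and $\mu_1$.

The probability that $P$, or $\mu$, lies in a given ball of radius $\delta^s$ is $\lessapprox\delta^{\kappa s}$. This holds uniformly for $s\in[0,1]$, since by monotonicity it is enough to check arbitrarily fine finite sets of $s$. Let $S$ be the $\delta$-neighborhood of $\mathcal{A}$. Let $\nu$ be the image of normalized Lebesgue measure on $\mathcal{M}+[0,\delta)$ under the map $\omega(m)=(1,m)/|(1,m)|$. Then $S$ and $\nu$ satisfy the hypotheses of Theorem \ref{BourgainThm} for large $j$. (For $\rho<\delta$ we have $\nu(B)\lessapprox(\rho/\delta)\delta^\kappa\leq\rho^\kappa$.)

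The pair $(P_1,\mu_1)$ lies in $\mathcal{A}\times\mathcal{M}$ with probability at least $1/2$. It is uniform of dimension $h(P_1)+h(\mu_1)$, so it takes $\approx\#\mathcal{A}\,\#\mathcal{M}$ values there. Hence there are $\approx\#\mathcal{M}$ elements $m\in\mathcal{M}$ for which the set $\mathcal{A}(m)$ of points of $\mathcal{A}$ occurring together with $m$ has size $\approx\#\mathcal{A}$. The corresponding arcs $\omega([m,m+\delta))$ have total $\nu$-measure $\approx1$. So one of them contains a direction $\omega$ for which the conclusion of Theorem \ref{BourgainThm} holds.

For this $m$, let $S'$ be the $\delta$-neighborhood of $\mathcal{A}(m)$, so that $|S'|\approx|S|$. After multiplication by a factor comparable to $1$, the set $\omega\cdot S'$ lies within $O(\delta)$ of the set of values of $U+\mu V$. Therefore
\[
\delta^{-\eta-h(P_1)/2}\lessapprox\mathcal{E}_\delta(\omega\cdot S')\lessapprox\delta^{-h((U+\mu V)_1)},
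\]
and so $h((U+\mu V)_1)\geq\frac12h(P_1)+\eta$.
\end{proof}

\end{document}
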